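\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\re}{Re}

\title[Independent square roots and omega results of both signs]{Independent square roots and omega results of both signs for the divisor and circle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Write $d(n)$ for the divisor function and $r(n)$ for the number of representations of $n$ as a sum of two squares, and put
\[
\Delta(x)=\sum_{n\le x}d(n)-x\log x-(2\gamma-1)x,\qquad P(x)=\sum_{n\le x}r(n)-\pi x .
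\]
We use $\log_j$ for the $j$-fold iterated logarithm. The notation $f=\Omega_+(g)$ means that $\limsup f/g>0$, the notation $f=\Omega_-(g)$ means that $\liminf f/g<0$, and $\Omega_\pm$ means that both hold.

Hardy \cite{Ha} found positive values of $\Delta(x)$, and negative values of $P(x)$, of size at least a constant times $(x\log x)^{1/4}$. Hafner \cite{Hf} gained a power of $\log_2x$. Soundararajan \cite{So} gained a larger power without control of the sign, and gave reasons to think that his bounds are essentially best possible. Lamzouri \cite{La2} has now proved
\[
\Delta(x)=\Omega_+\big((x\log x)^{\frac14}(\log_2x)^{\frac34(2^{4/3}-1)}\big),\qquad
P(x)=\Omega_-\big((x\log x)^{\frac14}(\log_2x)^{\frac34(2^{1/3}-1)}\big).
\]

All these arguments depend on the positivity of $d(n)$ and $r(n)$, and much less is known about the opposite signs. The best published result is still that of Corr\'adi and K\'atai \cite{CK} from 1967. Refining work of Gangadharan \cite{Ga}, they showed that for some $c>0$
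\begin{equation}\label{CK}
P(x)=\Omega_+\big(x^{\frac14}\exp(c(\log_2x)^{\frac14}(\log_3x)^{-\frac34})\big),
\end{equation}
with the same $\Omega_-$ bound for $\Delta(x)$. When the coefficients oscillate, this difficulty affects both signs. Let $f=\sum\lambda_f(n)n^{(w-1)/2}e(nz)$ be a normalized cuspidal Hecke eigenform of weight $w$ for $SL_2(\mathbb Z)$, where $e(z)=e^{2\pi iz}$, and put
\[
S_f(x)=x^{-\frac{w-1}2}\sum_{n\le x}\lambda_f(n)n^{\frac{w-1}2}.
\]
Hafner and Ivi\'c \cite{HI} proved an $\Omega_\pm$ result for $S_f(x)$ of the strength of \eqref{CK}. The factor gained over $x^{1/4}$ in these results is smaller than every power of $\log x$. We gain such a power in each case.

\begin{theorem}\label{T1}
Let $\kappa<\kappa_0=\frac12(3-\sqrt7)=0.1771\ldots$. Each of $P(x)$, $\Delta(x)$ and $S_f(x)$ is
\[
\Omega_\pm\big(x^{\frac14}(\log x)^{\kappa}\big).
\]
\end{theorem}

For Ramanujan's function this reads $\sum_{n\le x}\tau(n)=\Omega_\pm(x^{23/4}(\log x)^\kappa)$.

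The method also shows where large values may be found. It is known that for a suitable constant $H$ every interval $[X,X+H\sqrt X]$ with $X$ large contains values of $\Delta$ and $P$ of both signs and of size $\gg X^{1/4}$; see Ivi\'c \cite{Iv2} and Heath-Brown and Tsang \cite{HT}. We gain a power of $\log H$ in every such interval.

\begin{theorem}\label{T2}
Let $R$ be one of $P$, $\Delta$ and $S_f$, and let $\kappa<\frac16$. For all sufficiently large $H$ and all $X\ge H^2$ there are points $x_+,x_-\in[X,X+H\sqrt X]$ with
\[
R(x_+)\ge X^{\frac14}(\log H)^{\kappa},\qquad R(x_-)\le-X^{\frac14}(\log H)^{\kappa}.
\]
For $\kappa<\kappa_0$ the same holds for an unbounded set of $H$, and all $X\ge H^2$.
\end{theorem}

Both theorems come from a result on linear forms in square roots. Given $E>0$, call a finite set $\B$ of positive integers \emph{$E$-independent} if
\[
\Big|\sum_{b\in\B}h_b\sqrt b\Big|\ge e^{-E}
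\]
whenever the $h_b\in\{0,\pm1,\pm2\}$ are not all zero. Let $\rho(\M,E)$ be the largest size of an $E$-independent subset of $\M$. If $\M$ consists of $M$ integers up to $N$ and $E\ge\log N$, then the box principle gives $\rho(\M,E)\ll\min(E,M)$. We show that this bound is nearly attained at many scales $E$.

\begin{theorem}\label{T3}
There is an absolute constant $c>0$ with the following property. Let $q\ge3$ be squarefree, let $\M$ be a set of $M$ divisors of $q$, and let $0<G\le M^{3/2}$. Then for some $E\in[G/\sqrt M,G]$ we have
\[
\rho(\M,E)\ge\frac{c\min(E,M)}{(\log q)^5}.
\]
In particular $\rho(\M,M^{3/2})\ge cM/(\log q)^5$.
\end{theorem}

By comparison, taking norms requires $E$ to be about the degree of the field generated by the square roots, and this degree is exponential in the number of primes involved. See \cite{AFIT} for a recent form of that argument, and \cite{EHS} for an ineffective bound from the subspace theorem. The same obstacle restricts the range in Lamzouri's work \cite{La1} on the distribution of $\Delta$ and $P$.

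Here is an outline of the proof. By Vorono\"i's formula, each of our error terms behaves like the real part of a series $\sum a(n)n^{-3/4}e(t\sqrt n)$. A Riesz product aligns the terms belonging to an $E$-independent set at some point of any interval of length $4e^{2E}$. Thus everything rests on Theorem \ref{T3}.

Suppose that $\rho(\M,E)$ is much smaller than $M$. Then there are small integer vectors $v_n$ in a space of low dimension, and a real linear form $\xi$, such that $\xi(v_n)$ is very close to $\sqrt n$. Galois conjugation changes the signs in a sum $\sum\pm v_n/\sqrt n$, so most conjugates of this point lie very near one of the $O(\sqrt M)$ hyperplanes $\xi=j$ with $j\in\mathbb Z$ and $|j|\le2\sqrt M$. Minkowski's theorem gives an integer polynomial which is small on these hyperplanes, and by taking norms we find that it vanishes at all the sums. A zero estimate shows this to be impossible. In this form the argument needs $E$ to be about $M^{3/2}$, and it gives the exponent $\frac16$.

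To pass $\frac16$ we use many values of $E$ at once. If Theorem \ref{T1} were false, then $\rho(\M,E)$ would be small throughout a long range of $E$, and the coarser approximations would involve fewer variables. The auxiliary polynomial needs high degree only in these few variables, since the finer approximations enter as small corrections. This step was suggested by the evaluation of functions from blocks of digits of doubling length, as in Brent \cite{Br}.

We do not reach the expected truth. The random model in \cite{So} suggests that Theorem \ref{T1} holds for every $\kappa<\frac14$. Our argument would give this if the factor $\sqrt M$ in Theorem \ref{T3} could be replaced by $M^\epsilon$. That factor is the typical size of a sum of $M$ signs, and we have not been able to remove it.

\section{The key Lemma}

Let $a(n)$ be complex numbers with $|a(n)|\le An^{1/10}$, and consider the finite sum
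\[
F(t)=\re\sum_{n\le Y}\frac{a(n)}{n^{3/4}}\,e(t\sqrt n).
\]
The use of a product of non-negative kernels in the next Lemma is classical; compare the proof of Kronecker's theorem by Bohr and Jessen \cite{BJ}. The point to be checked is that the terms outside $\B$ do no harm.

\begin{lemma}\label{L4}
Let $2\le N\le Y$ and $E\ge\sqrt N$. Let $\B$ be an $E$-independent set of squarefree integers in $[1,N]$. Every interval of length $4e^{2E}$ contains a point $t$ with
\[
F(t)\ge\frac16\sum_{b\in\B}\frac{|a(b)|}{b^{3/4}}-O(A),
\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
Let $\Lambda(u)=\max(0,1-|u|)$, whose Fourier transform is $K(y)=(\sin\pi y/\pi y)^2$. Put
\[
F_1(t)=\int F\Big(t+\frac u{2\sqrt N}\Big)\Lambda(u)\,du=\re\sum_{n\le Y}a_1(n)e(t\sqrt n),\qquad
a_1(n)=\frac{a(n)}{n^{3/4}}K\Big(\frac{\sqrt n}{2\sqrt N}\Big).
\]
The factor $K$ here is at least $4/\pi^2$ for $n\le N$, and it is always at most $\min(1,N/n)$. Hence
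\begin{equation}\label{l1}
\sum_n|a_1(n)|\ll AN^{7/20},\qquad\sum_{n>N^2}|a_1(n)|\ll A.
\end{equation}

Write $a(b)=\omega_b|a(b)|$ with $|\omega_b|=1$, and form the non-negative function
\[
J(t)=\prod_{b\in\B}\big(1+\re(\omega_be(t\sqrt b))\big)=\sum_{h\in\{0,\pm1\}^{\B}}c(h)e(-t\lambda_h),\qquad\lambda_h=\sum_{b\in\B}h_b\sqrt b.
\]
We have $|c(h)|=2^{-|h|}$, where $|h|$ is the number of non-zero entries of $h$. By hypothesis any two of the $\lambda_h$ differ by at least $e^{-E}$. Let $t_0$ be the midpoint of the given interval, let $U=e^{2E}$, and define
\[
\mu(\theta)=\int J(t_0+Uu)\,e((t_0+Uu)\theta)\Lambda(u)\,du=\sum_hc(h)e(t_0(\theta-\lambda_h))K(U(\theta-\lambda_h)).
\]
At most one $h$ satisfies $|\theta-\lambda_h|<\frac12e^{-E}$, and the others contribute $\ll\sum_{j\ge1}(je^{E})^{-2}\ll e^{-2E}$. In particular
\[
|\mu(0)-1|\le\sum_{j\ge1}\frac1{(\pi je^E)^2}\le\frac16,\qquad
\mu(\sqrt b)=\frac{\overline{\omega_b}}2+O(e^{-2E})\quad(b\in\B).
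\]

Now let $n\le N^2$ with $n\notin\B$, and suppose that $|\sqrt n-\lambda_h|<\frac12e^{-E}$. Square roots of distinct squarefree integers are linearly independent over $\Q$, so $\sqrt n-\lambda_h$ is a non-zero algebraic integer. Its degree is at most $2^{|h|+1}$, and its conjugates have size at most $2N^{3/2}$. Taking the norm gives $E\le2^{|h|+1}\log(2N^{3/2})$, so that $|c(h)|\ll(\log N)/E$. Whether or not such an $h$ exists, we therefore have $\mu(\sqrt n)\ll(\log N)/\sqrt N$. For $n>N^2$ we use $|\mu(\sqrt n)|\le\mu(0)$.

Combining these estimates with \eqref{l1}, we obtain
\[
\int F_1(t_0+Uu)J(t_0+Uu)\Lambda(u)\,du=\re\sum_na_1(n)\mu(\sqrt n)\ge\frac2{\pi^2}\sum_{b\in\B}\frac{|a(b)|}{b^{3/4}}-O(A).
\]
The left side is at most $\mu(0)\max_{|t-t_0|\le U+1}F(t)$. Since $\frac67\cdot\frac2{\pi^2}>\frac16$, the Lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

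In this section we assume Theorem \ref{T3}. Uniformly for $X\le x\le2X$ we have the truncated Vorono\"i formulae (see Chapters 3 and 13 of \cite{Iv1})
\begin{align*}
\Delta(x)&=\frac{x^{1/4}}{\pi\sqrt2}\sum_{n\le X}\frac{d(n)}{n^{3/4}}\cos\Big(4\pi\sqrt{nx}-\frac\pi4\Big)+O(X^\epsilon),\\
P(x)&=-\frac{x^{1/4}}{\pi}\sum_{n\le X}\frac{r(n)}{n^{3/4}}\cos\Big(2\pi\sqrt{nx}+\frac\pi4\Big)+O(X^\epsilon).
\end{align*}
The first formula holds for $S_f(x)$ when $d(n)$ is replaced by $\lambda_f(n)$ (Theorem 1.1 of \cite{Ju}). Thus for each choice of $R$, and for either sign,
\begin{equation}\label{vor}
\pm R(x)=x^{\frac14}F(\beta\sqrt x)+O(X^\epsilon).
\end{equation}
Here $\beta$ is $1$ or $2$, and $F$ is as in \S2 with $Y=X$ and with $a(n)$ a fixed non-zero multiple of $g(n)=d(n)$, $r(n)/4$ or $\lambda_f(n)$.

The function $g$ is multiplicative, it satisfies $|g(n)|\le d(n)$, and there are $\gg y/\log y$ primes $p\le y$ with $|g(p)|\ge\frac12$ when $y$ is large. For $\lambda_f$ these facts follow from Deligne's bound \cite{De} and Rankin's formula $\sum_{p\le y}\lambda_f(p)^2\sim y/\log y$ \cite{Ra}.

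Fix an integer $k\ge50$ and a real number $\nu\in[\frac75,\frac32]$. Let $y$ be large and put $N=y^k$. Take $\M$ to be the set of products of $k$ distinct primes $p\le y$ with $|g(p)|\ge\frac12$, and take $q=\prod_{p\le y}p$. Then
\[
N(\log N)^{-k}\ll M\le N,\qquad\log q\ll N^{1/k},\qquad|a(n)|\gg1\quad(n\in\M),
\]
with constants depending on $k$ and $R$. Theorem \ref{T3} with $G=M^\nu$ supplies a number $E$ with
\begin{equation}\label{win}
M^{\nu-\frac12}\le E\le M^\nu
\end{equation}
and an $E$-independent set $\B\subset\M$ such that
\[
\sum_{b\in\B}\frac{|a(b)|}{b^{3/4}}\gg\min(E,M)N^{-\frac34-\frac5k}.
\]
The right side tends to infinity with $y$, and $E\ge\sqrt N$.

Suppose that $H\ge12e^{2E}$ and $X\ge H^2$. Then $X\ge N$ and $X+H\sqrt X\le2X$. As $x$ runs over $[X,X+H\sqrt X]$, the number $\beta\sqrt x$ covers an interval of length at least $H/3\ge4e^{2E}$. By Lemma \ref{L4} and \eqref{vor} there are points $x_\pm\in[X,X+H\sqrt X]$ with
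\begin{equation}\label{main}
\pm R(x_\pm)\ge X^{\frac14}\min(E,M)M^{-\frac34-\frac6k}.
\end{equation}

Given a large $H$, take $\nu=\frac32$ and define $y$ by $N^{3/2}=\frac13\log H$. Then $M\le E\le\frac13\log H$, so \eqref{main} applies. Its right side is $X^{1/4}(\log H)^{1/6-4/k+o(1)}$. Taking $k$ large proves the first assertion of Theorem \ref{T2}.

Next take $\nu=\frac14(3+\sqrt7)=1.411\ldots$, which is chosen so that
\[
\frac1{4\nu}=1-\frac3{4\nu-2}=\kappa_0.
\]
The upper bound in \eqref{win} gives $M^{1/4}\ge E^{\kappa_0}$. The lower bound gives $EM^{-3/4}\ge E^{\kappa_0}$ and $M^6\le E^7$. Hence the right side of \eqref{main} is at least $X^{1/4}E^{\kappa_0-7/k}$. We choose $H=12e^{2E}$, which tends to infinity with $y$. Taking $k$ large proves the second assertion of Theorem \ref{T2}, and the case $X=H^2$ gives Theorem \ref{T1}.

\section{Proof of Theorem \ref{T3}}

We need the following zero estimate. Its important feature is that $M$ need be only slightly larger than the dimension.

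\begin{proposition}\label{P5}
There is an absolute constant $C$ with the following property. Let $\M$ be a set of $M\ge3$ squarefree positive integers. For $n\in\M$ let $v_n$ be a non-zero vector in $\Q^D$, and put $y_n=v_n/\sqrt n$. Suppose that $M\ge CD(\log M)^4$. Then there is a non-empty set $\N\subset\M$ such that any polynomial of degree at most $M^2$ which vanishes at all the points
\[
\sum_{n\in\mathcal S}y_n\qquad(\mathcal S\subset\N)
\]
vanishes on the linear span of the $y_n$ with $n\in\N$.
\end{proposition}

We prove this in \S5, and deduce Theorem \ref{T3} now. Put $L=\log q$ and $\delta=c/L^5$, where $c$ is sufficiently small. Implied constants in this section are absolute and do not depend on $c$. Suppose for a contradiction that
\begin{equation}\label{hyp}
\rho(\M,E)<\delta\min(E,M)\qquad\text{for all }E\in[G/\sqrt M,G].
\end{equation}
Since $\rho\ge1$ and $M\le q$, we have
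\begin{equation}\label{sizes}
M>1/\delta,\qquad\sqrt M<\delta G,\qquad\log M\le L.
\end{equation}

\subsection*{The approximations}
Define $I$ by $2^I\le\sqrt M<2^{I+1}$, so that $I+1\le2L$. For $0\le i\le I$ put $E_i=2^{i-I}G$. These numbers lie in the range of \eqref{hyp}, and they all exceed $1/\delta$.

Let $\B_i$ be an $E_i$-independent subset of $\M$ of the largest size. For each $n\in\M$ there are integers $v_{n,i,b}$ of size at most $4$ with
\[
\Big|2\sqrt n-\sum_{b\in\B_i}v_{n,i,b}\sqrt b\Big|\le2e^{-E_i}.
\]
This is trivial if $n\in\B_i$. Otherwise $\B_i\cup\{n\}$ admits a small linear form, in which $\sqrt n$ must have coefficient $\pm1$ or $\pm2$, and we rescale that form.

Let $v_n$ be the vector with entries $v_{n,i,b}$, where $0\le i\le I$ and $b\in\B_i$, and put $y_n=v_n/\sqrt n$. The linear forms $\xi_i(u)=\frac12\sum_{b\in\B_i}u_{i,b}\sqrt b$ satisfy
\begin{equation}\label{xi}
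|\xi_i(y_n)-1|\le e^{-E_i}.
\end{equation}
In particular $v_n\ne0$. The number of coordinates is $D=\sum_i|\B_i|\le2L\delta M\le2cM/(\log M)^4$, so Proposition \ref{P5} applies. Let $\N$ be the set which it provides, and let $V$ be the real span of the $y_n$ with $n\in\N$.

List the coordinates $u_{i,b}$ in order of increasing $i$, and retain those which are not linear combinations, on $V$, of earlier ones. The retained coordinates form a coordinate system on $V$. They fall into blocks $z_0,\dots,z_I$ according to the value of $i$, and the block $z_i$ consists of $d_i\le\delta E_i$ variables (possibly none). On $V$ the form $\xi_i$ depends only on $z_0,\dots,z_i$. The same is then true of $\ell_i$, where
\[
\ell_0=\xi_0,\qquad\ell_i=\xi_i-\xi_{i-1}\quad(1\le i\le I).
\]
Let $\K$ be the convex set of points $\sum_{n\in\N}c_ny_n$ with real $|c_n|\le2$. On $\K$ every coordinate has size at most $8M$, and by \eqref{xi}
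\begin{equation}\label{ell}
|\ell_0|\le4M,\qquad|\ell_i|\le4Me^{-E_i/2}\le e^{-E_i/4}\quad(1\le i\le I).
\end{equation}

\subsection*{A hypersurface close to the hyperplanes}
Put
\[
\Pi(u)=\prod_{|j|\le2\sqrt M}(u-j),
\]
the product being over integers $j$. Its degree is at most $5\sqrt M\le10G/E_0$. Expand $\Pi(\xi_I)=\Pi(\ell_0+\dots+\ell_I)$ formally into monomials in the $\ell_i$, and delete each monomial in which some $\ell_i$ has exponent greater than $10G/E_i$. This can happen only with $i\ge1$. Call the resulting polynomial on $V$ by the name $\Psi$.

The absolute values of the coefficients in the expansion sum to $e^{O(L\sqrt M)}$. So by \eqref{ell} and \eqref{sizes}
\begin{equation}\label{trunc}
|\Psi-\Pi(\xi_I)|\le e^{O(L\sqrt M)-5G/2}\le e^{-2G}\qquad\text{on }\K.
\end{equation}
The block $z_i$ occurs only in $\ell_i,\dots,\ell_I$. Hence the degree $t_i$ of $\Psi$ in this block is at most $\sum_{j\ge i}10G/E_j\le20G/E_i$, and
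\begin{equation}\label{deg}
\sum_{i=0}^Id_it_i\le20\delta G(I+1)\le40\delta LG.
\end{equation}

Call a point \emph{balanced} if it can be written as $y=\sum_{n\in\N}c_ny_n$ with $c_n\in\{0,\pm1\}$ and $|\sum c_n|\le2\sqrt M$. For such a point put $j=\sum c_n$. Fix $m\in\N$ and let $\eta=e^{-G/2}$. By \eqref{xi},
\[
|\xi_I(y\pm\eta y_m)-(j\pm\eta)|\le(M+1)e^{-G}\le\eta/2.
\]
The polynomial $\Pi$ changes sign at $j$, and $|\Pi(j+u)|\ge|u|/4$ for $|u|\le\frac12$. It follows from \eqref{trunc} that $\Psi$ has opposite signs at $y+\eta y_m$ and $y-\eta y_m$. Thus
\begin{equation}\label{near}
\text{for each balanced $y$ there is a real $u$ with $|u|\le e^{-G/2}$ and $\Psi(y+uy_m)=0$.}
\end{equation}
The change of sign near the balanced point $0$ also shows that $\Psi$ is not identically zero.

\subsection*{The auxiliary polynomial}
Let $t=\lceil80\delta LG\rceil$, and let $\mathcal P$ be the space of real polynomials having degree at most $t$ in each block $z_i$. Let $\mathcal U\subset\mathcal P$ consist of the products of $\Psi$ with polynomials having degree at most $t-t_i$ in $z_i$ for each $i$. By \eqref{deg} we have $t_i\le t$ and
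\[
\frac{\dim\mathcal U}{\dim\mathcal P}=\prod_{i=0}^I\prod_{j=1}^{d_i}\Big(1-\frac{t_i}{t+j}\Big)\ge1-\frac1t\sum_{i=0}^Id_it_i\ge\frac12.
\]
Members of $\mathcal P$ have total degree at most $T=(I+1)t\ll\delta L^2G$. Thus $TL\ll cG$ and $T\le M^2$. Consequently $\dim\mathcal P\le(D+1)^T\le e^{O(cG)}$. Also, each monomial in $\mathcal P$ and each of its first derivatives has size at most $e^{O(cG)}$ on $\K$.

Declare the monomials to be orthonormal, and choose orthonormal bases for $\mathcal U$ and for its orthogonal complement. Consider the closed box centred at $0$ with half-widths $e^{G/4}$ along the first basis and $e^{-G/4}$ along the second. Its volume is at least $2^{\dim\mathcal P}$. By Minkowski's theorem it contains a non-zero polynomial $Q$ with integer coefficients. We have $Q=Q_1+Q_2$, where $Q_1$ is a multiple of $\Psi$ with coefficients of size at most $e^{G/4+O(cG)}$, and $Q_2$ has coefficients of size at most $e^{-G/4+O(cG)}$. Therefore
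\begin{equation}\label{Qall}
|Q(y)|\le e^{G/4+O(cG)}\qquad\text{for all }y\in\K.
\end{equation}
If $y$ is balanced, then $Q_1$ vanishes at the nearby point given by \eqref{near}. The mean value theorem now gives
\begin{equation}\label{Qbal}
|Q(y)|\le|Q_1(y)-Q_1(y+uy_m)|+|Q_2(y)|\le e^{-G/4+O(cG)}.
\end{equation}

\subsection*{Taking norms}
Let $\mathcal S\subset\N$ and $y=\sum_{n\in\mathcal S}y_n$. Each $n$ divides $q$, so the coordinates of $\sqrt q\,y$ are algebraic integers. Hence $\alpha=q^{T/2}Q(y)$ is an integer of the field generated by the $\sqrt p$ with $p\mid q$.

For $\sigma$ in the Galois group of this field, write $\sigma(\sqrt n)=\chi_n(\sigma)\sqrt n$. Then $\sigma(y)=\sum_{n\in\mathcal S}\chi_n(\sigma)y_n\in\K$, and $|\sigma(\alpha)|=q^{T/2}|Q(\sigma(y))|$. The $\chi_n$ are distinct characters, so the mean square of $\sum_{n\in\mathcal S}\chi_n(\sigma)$ is $|\mathcal S|\le M$. It follows that $\sigma(y)$ is balanced for at least three quarters of all $\sigma$. By \eqref{Qall} and \eqref{Qbal}, the geometric mean of the numbers $|\sigma(\alpha)|$ is at most
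\[
\exp\Big(-\frac34\cdot\frac G4+\frac14\cdot\frac G4+O(cG)\Big)<1.
\]
Hence $\alpha=0$.

Thus $Q$ vanishes at all the subset sums. Its degree is at most $M^2$, and it is not identically zero on $V$. This contradicts the choice of $\N$ and proves the first assertion of Theorem \ref{T3}. The second follows on taking $G=M^{3/2}$, since $\rho(\M,E)$ is non-decreasing in $E$.

\section{Proof of Proposition \ref{P5}}

As in the zero estimates of Masser and W\"ustholz \cite{MW} and Philippon \cite{Ph}, we study translates of the components of an algebraic set, and their stabilizers. The usual argument uses up a new block of vectors at each change of dimension, and would require $M$ to be about $D^2$. We avoid this by following a single quantity which accounts for the components of all dimensions.

Throughout put $T=M^2$. For a subset $S$ of a finite-dimensional complex vector space $V$, let $\overline S$ be the set of common zeros of the polynomials of degree at most $T$ that vanish on $S$. For a finite family $Y$ in $V$, let $\Sigma(Y)$ be its set of subset sums, including $0$. Call $Y$ \emph{$b$-rich} if, for every complex subspace $A$, the image of $Y$ in $V/A$ spans a $\Q$-vector space of dimension at least $b\dim_{\C}(V/A)$. This property passes to quotients of $V$.

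\begin{lemma}\label{L6}
There is an absolute constant $C_1$ with the following property. Let $\dim V=m\ge1$, and let $Y$ be a $b$-rich family of at most $M$ vectors in $V$, where $b\ge C_1(\log M)^2$. Then $\overline{\Sigma(Y)}$ contains a translate of a subspace of dimension at least $m/(6\log M)$.
\end{lemma}

\begin{proof}
Put $W=16T$. Give an irreducible variety $X\subset V$ the weight $W^{\dim X}\deg X$, and let $\Phi(Z)$ be the total weight of the irreducible components of an algebraic set $Z$. Clearly $\Phi(Z\cup Z')\le\Phi(Z)+\Phi(Z')$.

Recall B\'ezout's inequality: if a polynomial of degree at most $t$ does not vanish identically on an irreducible $X$, then the components of its zero set in $X$ have dimension $\dim X-1$, and their degrees sum to at most $t\deg X$. Let $Z$ be defined by polynomials of degree at most $t\le W$. Induction on $\dim X$ gives
\begin{equation}\label{bez}
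\Phi(X\cap Z)\le\frac tW\Phi(X)\qquad\text{for irreducible }X\not\subset Z.
\end{equation}
Applying this to the components of an algebraic set $Z'\supset Z$, we obtain
\begin{equation}\label{mono}
\Phi(Z)\le\Phi(Z').
\end{equation}
In particular $\Phi(Z)\le\Phi(V)=W^m$.

Now let $Z$ be defined by polynomials of degree at most $T$, and let $y\in V$. Write $\Phi_y(Z)$ for the total weight of the components common to $Z$ and $Z+y$. A component $X'$ of $Z+y$ is a component of $Z\cup(Z+y)$ unless it is strictly contained in a component $X$ of $Z$. In that case $X\not\subset Z+y$, and $X'$ is a component of $X\cap(Z+y)$. By \eqref{bez} such $X'$ have total weight at most $\Phi(Z)/16$. The same holds with $Z$ and $Z+y$ interchanged. The union is defined by polynomials of degree at most $2T$, so \eqref{mono} gives
\begin{equation}\label{grow}
\Phi\big(\overline{Z\cup(Z+y)}\big)\ge\Phi\big(Z\cup(Z+y)\big)\ge\tfrac{15}8\Phi(Z)-\Phi_y(Z).
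\end{equation}

Start with $Z=\{0\}$. As long as some unused member $y$ of $Y$ satisfies $\Phi_y(Z)\le\frac34\Phi(Z)$, use it to replace $Z$ by $\overline{Z\cup(Z+y)}$. By induction $Z\subset\overline{\Sigma(Y')}$ at every stage, where $Y'$ is the family of used vectors. By \eqref{grow} each step multiplies $\Phi(Z)$ by at least $\frac98$. So the process stops after at most $9m\log W$ steps. At that point $\Phi_y(Z)>\frac34\Phi(Z)$ for every unused $y$.

Divide the components of the final $Z$ into classes, two components being in the same class if one is a translate of the other. The members of a class $\cC$ have a common stabilizer $A_{\cC}$ under translation. This is a Zariski closed subgroup of $V$, and hence a complex subspace. We may identify $\cC$ with a subset of $V/A_{\cC}$, and $|\cC|\le\Phi(Z)\le W^m$. Say that $y$ is \emph{attached} to $\cC$ if $|\cC\cap(\cC+y)|\ge\frac12|\cC|$.

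We claim that if $s$ vectors attached to $\cC$ are linearly independent over $\Q$ in $V/A_{\cC}$, then $2^s\le|\cC|$. This is a form of the Loomis--Whitney inequality. Extend these vectors to a $\Q$-basis of a finite-dimensional space containing $\cC$, and let $(x_1,x_2,\dots)$ be the coordinates of a uniformly random element of $\cC$. Let $y$ be the $j$-th of the $s$ vectors. Every coset of $\Q y$ that meets $\cC$ contains an element of $\cC\setminus(\cC+y)$, so at most $\frac12|\cC|$ such cosets meet $\cC$. The entropy of $x_j$ given all the other coordinates is therefore at least $\log2$. By the chain rule these $s$ conditional entropies sum to at most $\log|\cC|$, which proves the claim.

If $y$ is unused, then since $\Phi_y(Z)>\frac34\Phi(Z)$, the classes to which it is attached carry more than half the weight of $Z$. So for any non-empty collection of unused vectors there is a class to which more than half of them are attached. Repeating this observation, we find at most $3\log M$ classes such that every unused vector is attached to one of them. Let $A$ be the sum of their stabilizers. Counting the used vectors and applying the claim, we see that the image of $Y$ in $V/A$ spans a $\Q$-vector space of dimension at most
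\[
9m\log W+3\log M\cdot\frac{m\log W}{\log2}<\frac{bm}2,
\]
provided $C_1$ is large. Since $Y$ is $b$-rich, $\dim A>m/2$. Hence one of the stabilizers has dimension at least $m/(6\log M)$, and $Z$ contains a translate of it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
Put $b=\lceil C_1(\log M)^2\rceil$, $h=\lceil7(\log M)^2\rceil$ and $s=bh$. If $C$ is large then $M\ge sD$. Choose a non-zero subspace of $\Q^D$, of the least possible dimension $m$, which contains $v_n$ for at least $sm$ values of $n$. Let $\N$ consist of exactly $sm$ of these values. Then a subspace of dimension $j$ contains $v_n$ for at most $sj$ values of $n\in\N$.

A theorem of Horn \cite{Ho} states that a finite family of vectors with this last property can be partitioned into $s$ linearly independent families. Here each family must have exactly $m$ members. So the $y_n$ with $n\in\N$ split into $s$ bases of their complex span $V$, which has dimension $m$. Group these into families $Y_1,\dots,Y_h$, each made up of $b$ bases.

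We show that each $Y_i$ is $b$-rich. Let $\Gamma$ be its $\Q$-span. The automorphisms of $\C$, acting on coordinates, preserve $V$ and multiply the vectors $y_n$ by distinct characters with values $\pm1$. Thus $\dim_{\Q}\Gamma=bm$, and every invariant $\Q$-subspace of $\Gamma$ is spanned by some of the $y_n$. For complex subspaces $A\subset V$ put
\[
\phi(A)=\dim_{\Q}(\Gamma\cap A)-b\dim_{\C}A.
\]
We have $\phi(A+A')+\phi(A\cap A')\ge\phi(A)+\phi(A')$. So the sum of two subspaces maximizing $\phi$ also maximizes $\phi$, and there is a unique largest such subspace $A^*$. By uniqueness $A^*$ is preserved by all automorphisms of $\C$, and hence $\Gamma\cap A^*$ is spanned by members of $Y_i$. But $A^*$ contains at most $\dim A^*$ members of each basis, so $\phi(A^*)\le0$. Therefore $\phi(A)\le0$ for all $A$. The image of $\Gamma$ in $V/A$ thus has dimension at least $bm-b\dim A$, as required.

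Let $Q$ have degree at most $T$ and vanish on $\Sigma(Y_1)+\dots+\Sigma(Y_h)$. We show by induction on $i$ that $Q$ vanishes on a set
\[
x_i+A_i+\Sigma(Y_{i+1})+\dots+\Sigma(Y_h),
\]
where $x_i\in V$ and $A_i$ is a subspace of $V$ of codimension at most $m(1-1/(6\log M))^i$. For $i=0$ take $x_0=0$ and $A_0=0$.

Suppose that this holds for some $i<h$. We may assume that $A_i\ne V$. Choose a complement $V'$ to $A_i$ in $V$, and let $Y'$ be the projection of $Y_{i+1}$ to $V'$ along $A_i$. This family is $b$-rich. By Lemma \ref{L6}, the set $\overline{\Sigma(Y')}\subset V'$ contains a translate $x'+A'$ of a subspace with $\dim A'\ge\dim V'/(6\log M)$. For each
\[
a\in x_i+A_i+\Sigma(Y_{i+2})+\dots+\Sigma(Y_h),
\]
the polynomial $v\mapsto Q(a+v)$ on $V'$ vanishes on $\Sigma(Y')$, and hence on $x'+A'$. So we may take $x_{i+1}=x_i+x'$ and $A_{i+1}=A_i+A'$.

Finally $A_h$ has codimension at most $mM^{-7/6}<1$. Hence $Q$ vanishes on $V$, which proves the Proposition.
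\end{proof}

\end{document}
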